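\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Sl}{\mathbb S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\p}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\s}{\sigma}
\newcommand{\vt}{\vartheta}
\newcommand{\f}{\varphi}
\newcommand{\ab}{\bar\alpha}
\DeclareMathOperator{\diver}{div}
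\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}

\title{Euler equations and the energy cascade:\\ loss of energy at the first blow-up time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The phenomenology of turbulence assumes that an ideal fluid can pass its kinetic energy to infinitely small scales in finite time. We prove that this can happen to a smooth solution of the three-dimensional Euler equations. We construct a bounded flow on the periodic box that loses all but an arbitrarily small fraction of its energy at its first singularity. The driving force is $C^\infty$ in space and time up to and including the singular time, and is arbitrarily small in any given $C^k$. The intermittency dimension of the cascade is $3$.
\end{abstract}

\section{Introduction}

In Richardson's picture of turbulence, eddies break up and hand their energy to smaller eddies. Onsager \cite{onsager} observed that infinitely many such steps might be completed in finite time, so that a fluid could lose kinetic energy without viscosity. For the Euler equations
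\begin{equation}\label{ee}
\p_tu+u\cdot\n u+\n p=f,\qquad \diver u=0,
\end{equation}
the part of this prediction that concerns weak solutions is now a theorem. Let $u_q$ be the Littlewood--Paley pieces of $u$ and let $\langle\cdot\rangle$ be the space-time average. The energy balance holds whenever
\[
\varepsilon=\limsup_{q\to\infty}2^q\langle|u_q|^3\rangle
\]
vanishes \cite{cet,ccfs}. It fails for some solutions of any H\"older class below $1/3$ \cite{isett,bdsv}, and intermittent examples are known \cite{nv}. These solutions are made by convex integration, and they do not show that the cascade can develop out of a smooth flow.

The question for smooth flows is the following. Suppose that $f$ is smooth on $[0,T_*]$ and $u$ is smooth on $[0,T_*)$. Then $u(t)$ has a weak $L^2$ limit $u(T_*)$. Can this limit have less energy than $\lim_{t\uparrow T_*}\frac12\|u(t)\|_2^2$? The possible defect has been studied under assumptions on the blow-up rate by Shvydkoy \cite{shv}, Leslie and Shvydkoy \cite{ls}, and Chae and Wolf \cite{cw}. Cheskidov and Shvydkoy \cite{cs} described the cascade of a general field by its active volumes and its intermittency dimension, which on a box of unit volume are
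\begin{equation}\label{dim}
V_q=\frac{\langle|u_q|^2\rangle^3}{\langle|u_q|^3\rangle^2},\qquad D=3-\liminf_{q\to\infty}\frac{\log_2(1/V_q)}{q}.
\end{equation}
They derived the scaling laws of the $\beta$-model from the hypothesis $\varepsilon<\infty$, and pointed out that this hypothesis is not known for smooth solutions up to a blow-up time.

Two lines of work come close to the question. The mixing constructions of Bru\`e and De Lellis \cite{bd} and their refinements, such as \cite{cp}, do lose energy at a first singular time. Their forces are at best H\"older continuous at that time. This is unavoidable for flows that are independent of one coordinate, as those are, since a Lipschitz force keeps the planar vorticity bounded. On the other hand, blow-up from smooth data is now known. Building on the layer cascades of C\'ordoba and Mart\'inez-Zoroa \cite{cm1,cm2}, it was obtained with a smooth force by Alp\"oge and Buckmaster \cite{ab}, and with no force by OpenAI \cite{openai} and by Alp\"oge, Buckmaster and Coiculescu \cite{abc}. In those cascades the gradient grows while the energy of the successive layers tends to zero. For instance, the velocity in \cite{abc} is bounded and converges smoothly away from one point, so it keeps all of its energy.

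The objective of this paper is to show that energy can be lost. We write $\T=\mathbb R/2\pi\mathbb Z$ and use normalized measure on tori.

\begin{theorem}\label{t:main}
For every $\delta>0$ and $k\in\mathbb N$ there are a time $T_*\in(0,\delta)$, a force $f\in C^\infty([0,T_*]\times\T^3)$ with $\|f\|_{C^k}<\delta$, and a bounded solution
\[
u\in C^\infty([0,T_*)\times\T^3)\cap C_w([0,T_*];L^2)
\]
of \eqref{ee} such that $u(0)$ is a steady shear flow with $\|u(0)\|_2=1$, and
\[
\|u(t)\|_2^2\ge1-\delta\quad\text{for all }t<T_*,\qquad \|u(T_*)\|_2^2\le\delta .
\]
\end{theorem}

The following further properties are proved in Corollary~\ref{c:int}.
\begin{itemize}
\item[-] The flow can also be started from rest.
\item[-] The total energy flux through the wavenumber $2^q$ has a positive limit as $q\to\infty$.
\item[-] The dimension $D$ equals $3$, and $\varepsilon=\infty$.
\end{itemize}
The force is not zero, and no claim is made about the vanishing viscosity limit (see Section~\ref{s:future}).

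The proof shares its outline with \cite{cm2,ab,abc}. Each generation amplifies a tiny seed of the next, and expansions of slowly increasing order keep the force smooth. The use of a smooth force to steer a layer and to stop its motion appears in \cite{ab}. Asymmetric wave profiles and Fourier truncation between steps appear in \cite{abc}. As in \cite{bd}, the energy is stored in one velocity component, which is mixed by the other two. The difficulty is that each step must now transfer nearly all of the energy, so it is fully nonlinear and takes place in nearly all of the volume. The two main new ingredients are a vibration that makes the Euler flow obey Darcy's law, and an explicit Darcy flow that breaks up a layer almost completely.

Section~\ref{s:phen} reduces the theorem to one step of the cascade. Section~\ref{s:toda} gives the explicit breakup. Sections~\ref{s:cells}--\ref{s:euler} turn it into an Euler flow.

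\section{Phenomenology of the cascade}\label{s:phen}

\subsection{The mechanism}
This subsection is heuristic. Write points of $\T^3$ as $(x,h)$, with transversal variables $x=(y,z)$ and axial variable $h$. From now on $\n$, $\diver$, $\Delta$, the Leray projection $\PP$ and $\QQ=\mathrm{Id}-\PP$ act in $x$ only. A solution $u=(v,w)$ that is independent of $h$ is called \emph{columnar}. Without force, $v$ solves the planar Euler equations and $w$ is a passive scalar. The energy will be stored in $w$.

Let a smooth force shift the plane at height $h$ by $X(t,h)$. A particle with axial speed $w$ then feels the transversal force $w\,\p_t\alpha$, where $\alpha=-2\p_hX$. This produces the velocity $\PP(w\alpha)$, which is Darcy's law with gravity $\alpha$. Inertia spoils that law by a term quadratic in $\alpha$. The term is a gradient, however, if $\alpha\otimes\alpha$ is on average a multiple of the identity, and we arrange this by a fast sideways vibration. (Averaged forces of this kind are classical in vibrational convection \cite{gl}.) The fluid then moves as in a porous medium, and it stops when $\alpha$ is switched off. To rearrange layers of thickness $1/\la$ in time $\tau$ we need only $|\alpha|\sim1/(\la\tau)$. If $1/\tau$ is a small power of $\la$, the force is tiny together with many derivatives.

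Under Darcy's law an unstably stratified layer breaks into thin fingers. In the thin finger limit (see \cite{yortsos}) the ansatz $w=b(t,z)-r(t,z)\cos\vt$, with $\vt$ a fast variable along the layer, is exact provided
\begin{equation}\label{toda}
b_t=rr_z,\qquad r_t=rb_z .
\end{equation}
This is the continuum limit of the Toda lattice \cite{dm}. We find a solution that goes from $(b,r)=(\sin z,0)$ to nearly $(0,1)$. It turns a sinusoidal layer into much thinner sinusoidal layers of nearly the same amplitude, perpendicular to the old one. We make the increasing half of each new period occupy almost all of its volume, turn gravity by a right angle, and repeat.

\subsection{Scales and states}
For a small $\gamma>0$ and a large integer $\la$ put
\begin{gather*}
\La=\la^{\gamma^4},\qquad m=\la^{\gamma^2},\qquad \tau=\la^{-\gamma},\qquad \kappa=\tau^{1/10},\qquad \Omega=\tau^{-1/2},\\
\s=(\log\log\la)^{-2},\qquad d=(\log\la)^{-4},\qquad T=(\log\la)^3 .
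\end{gather*}
For any fixed $C$ and small $\gamma$ we have $\La^C\ll m$ and $m^C\ll1/\kappa$. An absolute constant $K\ge10$ will be fixed in Lemma~\ref{l:fingers}.

\begin{definition}
A pair $(v,w)$ on $\T^2$ with $\diver v=0$ is a \emph{$(\la,\gamma)$-state} if the following hold, possibly after exchanging $y$ and $z$.
\begin{itemize}
\item[(S1)] Its Fourier transform is supported in $|\xi_y|\le\la/m$, $|\xi_z|\le\la\La$.
\item[(S2)] $\|v\|_\infty+\|w\|_\infty\le2-\s$, \ $\tau\|\n v\|_\infty\le\kappa$, \ and $\tau\|\p_zv_z\|_\infty\le\kappa/m$.
\item[(S3)] There is a family of rectangles with disjoint interiors, called \emph{cells}, of the form
\[
|\la y-y_0|\le m,\qquad \varkappa|\la z-z_0|\le\pi/2-d,
\]
on each of which $|w-B-A\sin\varkappa(\la z-z_0)|\le\La^{-K}$. The constants $y_0$, $z_0$, $B$, $A>0$ and $\varkappa\in[\frac12,1]$ depend on the cell.
\end{itemize}
The \emph{area} $\mu$ of the state is the total measure of its cells. Its \emph{amplitude} $\mathfrak a$ is the smallest of the numbers $A$.
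\end{definition}

The next frequency and the next exponent will be
\[
\la'=\la M,\qquad M=\lceil m\La^{3K}\rceil,\qquad \gamma-\gamma^4\le\gamma'\le\gamma .
\]
The parameters that correspond to $(\la',\gamma')$ satisfy, for small $\gamma$,
\begin{equation}\label{primed}
\La^{1+\gamma^2/2}\le\La'\le\La^2,\qquad m'\le m\La^2,\qquad \tau'\le\tau\La^{-1/(2\gamma)} .
\end{equation}
Pressures are always normalized to have zero mean in $x$.

\begin{proposition}\label{p:step}
There are absolute constants $\gamma_0$ and $C$ such that the following holds for $\gamma\le\gamma_0$ and $\la\ge\la_*(\gamma)$. Let $u^0$ be an unforced columnar solution whose initial value is a $(\la,\gamma)$-state with area $\mu$ and amplitude $\mathfrak a\ge\frac12$. Let $I\subset\T$ be an open interval with $|I|\ge1$, and let $I'$ be the concentric interval of length $|I|-\s$. Then \eqref{ee} has a smooth solution $(u,p,f)$ on $[0,2T\tau]\times\T^3$ such that:
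\begin{itemize}
\item[(a)] $(u,p,f)=(u^0,p^0,0)$ for $t\le\tau/2$, and also for $h$ outside a compact subset of $I$;
\item[(b)] $(u,p,f)=(u^1,p^1,0)$ for $t\ge T\tau$, $h\in I'$, where $u^1$ is an unforced columnar solution and $u^1(T\tau)$ is a $(\la',\gamma')$-state with $\mu'\ge(1-C\s)\mu$ and $\mathfrak a'\ge(1-C\s)\mathfrak a$;
\item[(c)] $|u|\le3$, and $\|f\|_{C^j_{t,x,h}}\le\la^{-1/2}$ for $j\le1/(10\gamma)$.
\end{itemize}
\end{proposition}

\subsection{Proof of Theorem \ref{t:main}}
Put $d_1=\exp(-\sqrt{\log\la})$. Fix an odd $2\pi$-periodic function $\chi_0$ with
\begin{equation}\label{chi0}
|\chi_0|\le1-\s,\qquad \chi_0=1-\s\ \text{ on }[d_1,\pi-d_1],\qquad |\chi_0^{(j)}|\le C_jd_1^{-j}.
\end{equation}
Define $\mathsf w(\theta)=-\cos\vt$, where $\theta=\vt+\int_0^\vt\chi_0$. Each derivative of $\mathsf w$ is at most $\la^{o(1)}$, so truncation at frequency $\La$ changes $\mathsf w$ by less than any power of $1/\la$. After this truncation, the shear flow $v=0$, $w=\mathsf w(\la z)$ is a state with $\mathfrak a=1$, $\mu\ge1-\s$ and $|\|w\|_2^2-\frac12|\le\s$. We take it as $u(0)$, with $\gamma=\gamma_1\le\min\{\gamma_0,1/(10k)\}$ and $\la=\la_1$ large.

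Apply Proposition~\ref{p:step} repeatedly. This gives parameters $\la_n,\gamma_n$, times $t_1=0$, $t_{n+1}=t_n+T_n\tau_n$, and intervals $I_1=(-\pi,\pi)$, $I_{n+1}=I_n'$. We lower $\gamma_n$ to $\gamma_{n+1}=\gamma_n-\gamma_n^4$ if
\[
\la_{n+1}\ge\la_*(\gamma_{n+1})\quad\text{and}\quad\log\log\la_{n+1}\ge\gamma_{n+1}^{-4},
\]
and we keep it unchanged otherwise. Then $\gamma_n\to0$. The numbers $L_n=\log\log\la_n$ satisfy $\frac12L_n^{-1/2}\le L_{n+1}-L_n\le1$. Hence $\bar\s:=\sum\s_n\le CL_1^{-1/2}$, which is as small as we wish, and
\[
\mu_n,\ \mathfrak a_n,\ |I_n|/2\pi\ \ge\ 1-C\bar\s\qquad\text{for all }n.
\]
By \eqref{primed}, $T_*=\lim t_n$ satisfies $T_*\le t_n+2T_n\tau_n$ for every $n$.

At step $n$ we replace the columnar solution on $\{t_n\le t\le T_*,\ h\in I_n\}$ by the solution of the proposition. By (a) and (b) the result is again a smooth solution. Only finitely many steps affect any time $t<T_*$. By (c) the sum of the forces converges in every $C^j([0,T_*]\times\T^3)$ and is small in $C^k$. Since $|u|\le3$, the derivative $\p_tu$ is bounded in $H^{-1}$, so the weak limit $u(T_*)$ exists. The energy equality gives $|\|u(t)\|_2^2-\frac12|\le C\bar\s$ for $t<T_*$.

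The diameters of the cells tend to zero, and the variance of the sine over a cell tends to $\frac12$. Therefore
\[
\liminf_{n\to\infty}\|u(t_n)-g\|_2^2\ge\tfrac12-C\bar\s
\]
for every continuous $g$, and by density for $g=u(T_*)$. By weak convergence,
\[
\|u(T_*)\|_2^2=\lim_{n\to\infty}\big(\|u(t_n)\|_2^2-\|u(t_n)-u(T_*)\|_2^2\big)\le C\bar\s .
\]
The scaling $u\mapsto cu(ct)$ with $c=1/\|u(0)\|_2$ completes the proof. \qed

\section{Breakup of a layer}\label{s:toda}

\begin{lemma}\label{l:toda}
For small $\s$, system \eqref{toda} has a smooth solution $(\mathsf b,\mathsf r)$ on $(-\infty,0]\times(-\frac\pi2,\frac\pi2)$ with the following properties, where $\rho=\frac\pi2-|z|$:
\begin{itemize}
\item[(i)] $0<\mathsf r<1$, $\mathsf b_z>0$, and $\mathsf b\to\sin z$ as $t\to-\infty$;
\item[(ii)] $\s^{C}(|t|^{1/2}+\rho^{-1/2})-C\le\log(1/\mathsf r)\le\s^{-C}(|t|+\rho^{-1})$;
\item[(iii)] derivatives of order $j$ of $\mathsf b$ and $\log\mathsf r$ are bounded by $(\s^{-1}+\log(1/\mathsf r))^{C_j}$;
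\item[(iv)] $\mathsf r(0,z)\ge1-\s$ on an interval of length at least $\pi-C\s$.
\end{itemize}
\end{lemma}

\begin{proof}
We use the hodograph transform. Suppose that
\begin{equation}\label{epd}
t_{bb}=t_{rr}+t_r/r,\qquad z_b=rt_r,\qquad z_r=rt_b .
\end{equation}
Then the inverse of $(b,r)\mapsto(t,z)$ solves \eqref{toda} wherever the Jacobian is nonzero. In the variables $R=b+r$, $S=b-r$ the Jacobian is $-2rt_Rt_S$, and
\begin{equation}\label{RS}
R_z=\frac1{2rt_R},\qquad S_z=-\frac1{2rt_S}.
\end{equation}
On the triangle $-1<S<R<1$ put $\Sigma=\sqrt{(1+R)(1-S)}$ and $\omega=\sqrt{1-b^2}\le\Sigma$. With $c=\s^2$ define
\begin{gather*}
t=-P+c(N_++N_-),\qquad N_\pm=\big((1\mp R)(1\mp S)\big)^{-1/2},\\
P=\int_R^1\frac{d\xi}{\sqrt{(1-\xi^2)(\xi-R)(\xi-S)}}=\frac{2\mathbf K(\nu)}\Sigma,\qquad \nu=1-\frac{4r}{\Sigma^2}.
\end{gather*}
Here $\mathbf K(\nu)=\int_0^{\pi/2}(1-\nu\sin^2\xi)^{-1/2}d\xi\ge\pi/2$ is the complete elliptic integral. We use the following standard facts. The function $2\mathbf K+\log(1-\nu)$ is bounded, and so are the functions $((1-\nu)\p_\nu)^j\mathbf K$ for $j\ge1$. The function $(1-\nu)\mathbf K'$ is bounded below by a positive constant and tends to $\frac12$ as $\nu\to1$.

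Each function $((\xi-b)^2-r^2)^{-1/2}$ solves the first equation in \eqref{epd}, and $P$ is a contour integral of such functions. So $t$ solves it too. The function $t$ is even in $b$, and $rt_r\to1/\omega$ as $r\to0$. Hence \eqref{epd} holds with
\begin{equation}\label{zdef}
z=\arcsin b+\int_0^r\xi\,t_b(b,\xi)\,d\xi .
\end{equation}

\emph{Monotonicity.} In the region $t\le0$, differentiation gives
\begin{equation}\label{tS}
-t_S=\frac{|t|}{2(1-S)}+\frac{2\mathbf K'\nu_S}{\Sigma}+\frac{cN_-}{1-S^2},\qquad
\frac{2\mathbf K'\nu_S}{\Sigma}\asymp\frac{1-R}{r\Sigma(1-S)} .
\end{equation}
In this region $c\sqrt{(1+R)/(1-R)}=c\Sigma N_+\le2\mathbf K$. If $r\ge1-R$, then $1-\nu\ge\frac23$, so $\mathbf K\le2$. Since $1+R\ge2r$, it follows that $r\le8c^{-2}(1-R)$. In all cases, therefore,
\begin{equation}\label{corner}
1-S\le Cc^{-2}(1-R),\qquad\text{and by symmetry}\qquad 1+R\le Cc^{-2}(1+S).
\end{equation}
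Now \eqref{RS} and \eqref{tS} give $0<S_z\le Cc^{-2}$. By symmetry $0<R_z\le Cc^{-2}$.

\emph{Global inversion.} For fixed $b$, the function $t$ runs from $-\infty$ to $+\infty$ as $r$ runs over $(0,1-|b|)$, and $t_r=t_R-t_S>0$ where $t\le0$. So each level set $t=\text{const}\le0$ is a graph over $-1<b<1$, and $z$ increases along it.

We have $2\mathbf K=\Sigma|t|+c\Sigma(N_++N_-)$ and $\Sigma(N_++N_-)\ge2/\omega$. By \eqref{corner}, $1-R$ and $1+S$ are at least $c^2\omega^2/C$. Hence
\begin{equation}\label{logr}
|t|\omega+2c/\omega-C\le\log(1/r)\le C(|t|+1/\omega).
\end{equation}
Also $|t_b|\le(c\omega)^{-C}\log(2/r)$. Thus \eqref{zdef} and \eqref{logr} give
\[
|z-\arcsin b|\le(c\omega)^{-C}r\le c^{-C}\omega .
\]
So $z$ covers $(-\frac\pi2,\frac\pi2)$ on every level set, and the inverse map is a solution satisfying (i). The last display also gives $\rho\le c^{-C}\omega$, and the bound on $b_z$ gives $\omega^2\le Cc^{-2}\rho$. So (ii) follows from \eqref{logr}.

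\emph{Derivatives.} In the variables $(b,\log r)$, each derivative of $t$ is bounded by a power of $c^{-1}+\omega^{-1}+\log(1/r)$. The same holds for $R_z$ and $S_z$, because their denominators in \eqref{RS} are at least $c^2/C$ in size. The entries of the inverse Jacobian matrix are
\[
b_z=(\log r)_t=\tfrac12(R_z+S_z),\qquad b_t=\tfrac r2(R_z-S_z),\qquad(\log r)_z=-t_bR_zS_z .
\]
The chain rule and \eqref{logr} give (iii).

\emph{The final time.} Let $t=0$ and $b\ge0$. Then $N_-\le N_+$, so $\pi\le2\mathbf K\le2c\Sigma N_+$, which gives $1-R\le c^2$. By \eqref{RS} and \eqref{tS},
\[
\frac{dz}{dS}\le C\,\frac{\min\{c^2,1-S\}}{(1-S)^{3/2}}+\frac{Cc}{(1+S)^{3/2}} .
\]
So the interval of $z\ge0$ on which $S\ge-1+\s$ has length at most $Cc\s^{-1/2}\le C\s$. For the other $z\ge0$ we have $r=b-S\ge1-\s$. Symmetry gives (iv).
\end{proof}

Since $\mathsf b-\sin z=\int_{-\infty}^t\mathsf r\mathsf r_z\,dt$, properties (ii) and (iii) imply
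\begin{equation}\label{decay}
|\p^j\mathsf r|+|\p^j(\mathsf b-\sin z)|\le\s^{-C_j}\exp\big(-\s^C(|t|^{1/2}+\rho^{-1/2})\big).
\end{equation}

\section{Active cells}\label{s:cells}

We now begin the proof of Proposition~\ref{p:step}. The exponent $\gamma$ is small and fixed, $\la\to\infty$, and all estimates are uniform over states. Constants $C$ do not depend on $\gamma$, on $\la$, or on the order of differentiation. After Lemma~\ref{l:fingers} they may depend on $K$.

We measure $x$ in units of $1/\la$ and $t$ in units of $\tau$. Thus $x\in\la\T^2$ and $t\in[0,2T]$, and transversal velocities are multiplied by $\la\tau$. We do not rescale $h$ or $w$. In these units the given solution is $(v^0,w^0,p^0)$, and we write $D_t^0=\p_t+v^0\cdot\n$.

\subsection{Orders of magnitude}\label{ss:orders}
The \emph{basic derivatives} are $m\p_y$, $\p_z$, $\p_h$, $\Omega^{-1}D_t^0$, and the derivative in an angle variable if there is one. We write $F=O(a)$ if, for every $j\ge0$, any $j$ basic derivatives of $F$ are bounded by $a\La^j\la^{o(1)}$. The $o(1)$ may depend on $j$ and $\gamma$. Note that $T$, $1/d$, $1/d_1$ and $\exp(\s^{-C})$ are all $\la^{o(1)}$. A function is \emph{tame} if it and its basic derivatives of every order are bounded by $\la^{o(1)}$. All cutoffs in $t,x,h$ below are tame, and ``near'' refers to neighbourhoods wide enough for such cutoffs.

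A term is \emph{negligible} if it is $O(\la^{-N})$, where $N$ may be prescribed as large as we wish. Until Section~\ref{ss:end}, identities are understood up to negligible terms. The other bounds do not depend on $N$, except through $\la^{o(1)}$. By interpolation with those bounds, it suffices to check negligibility in $L^2$.

We use the following iteration three times. Suppose that:
\begin{itemize}
\item[-] the residual $\mathcal R(U_0)$ of an equation has size $a$;
\item[-] the second derivative of $\mathcal R$, and a linear operator $\mathcal G$, multiply sizes by at most $L$;
\item[-] $\mathcal R'(U_0)\mathcal G-\mathrm{Id}$ multiplies sizes by a negative power of $\la$, and $aL^3$ is at most a negative power of $\la$.
\end{itemize}
Then each step $U\mapsto U-\mathcal G\mathcal R(U)$ gains a fixed power of $\la$. After finitely many steps the residual is negligible, and $U-U_0$ has size $La$. Sizes control all derivatives, so loss of derivatives is not an issue. In the same way, a finite Neumann series turns $\mathcal G$ into a right inverse of $\mathcal R'(U_0)$.

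\subsection{The ambient flow}

\begin{lemma}\label{l:amb}
{\rm(a)} We have
\begin{gather*}
\n v^0=O(\kappa),\qquad D^0_t\n v^0=O(\kappa^2),\qquad\p_zv^0_z=O(\kappa/m),\\
v^0=O(\la\tau),\qquad\n p^0=O(\la\tau\kappa),\qquad w^0,\ m\p_yw^0=O(1).
\end{gather*}
{\rm(b)} Let $\cK$ be a Fourier multiplier in $x$ whose symbol satisfies $|\p^j\cK(\xi)|\le C_j|\xi|^{-j}$. If $F=O(a)$, then $\cK F=O(a)$. If also $\diver U=0$ and $\n U=O(a')$, then $[U\cdot\n,\cK]F=O(aa')$.
\end{lemma}

\begin{proof}
Consider first the bounds without $D^0_t$. Split $\cK$ into dyadic pieces with kernels $K_i$. Then
\[
[U\cdot\n,\cK_i]F(x)=\int\n K_i(x-x')\cdot\big(U(x)-U(x')\big)F(x')\,dx',
\]
which is bounded by $C\|\n U\|_\infty\|F\|_\infty$. There are at most $C\log\la$ pieces with frequency below $\la$. The higher pieces annihilate constants, so we may replace $F(x')$ by $F(x')-F(x)$ and sum them. The same argument applies to $\cK F$. This gives (b).

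The functions $\curl v^0$ and $w^0$ are transported by $v^0$. At $t=0$ they obey the bounds in (a), by (S1), (S2) and Bernstein's inequality. As long as $|\n v^0|\le\kappa^{1/2}$, the differential of the flow is within $1/m$ of the identity. Then the first derivatives of $\curl v^0$ keep their size, and the argument above returns $|\n v^0|\le\kappa\la^{o(1)}$. So this bound holds on $[0,2T]$. Higher derivatives follow by induction and Gronwall's inequality. The remaining bounds follow from (S2) and
\[
D_t^0\n v^0=[v^0\cdot\n,\n\n^\perp\Delta^{-1}]\curl v^0,\qquad D_t^0v^0=-\n p^0=\QQ(v^0\cdot\n v^0).
\]

Finally, $D^0_t$ passes under the integral sign as the sum of the material derivatives in $x$ and $x'$. It turns $x-x'$ into $v^0(x)-v^0(x')$. So (b) with $j$ material derivatives needs only $j-1$ material derivatives of $\n v^0$, and it then yields the $j$-th. We conclude by induction on $j$.
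\end{proof}

Part (b) covers $\PP$, $\QQ$, the mean in $x$, and $\la^{-1}\n\Delta^{-1}$. Since $\PP$ annihilates gradients,
\begin{equation}\label{key}
\PP(e_z\p_zF)=-\PP(e_y\p_yF)=O(\La a/m)\qquad\text{if }F=O(a).
\end{equation}

Let $I''$ be the interval concentric with $I$ of length $|I|-\s/2$. Choose a tame $\eta\in C_c^\infty(I)$ with $\eta'=1$ on $I''$. Choose $\beta\in C_c^\infty(1,T-1)$ with $0\le\beta\le1$, $\int\beta\ge T/2$, and bounded derivatives. Put
\[
\ab=-\beta(t)\eta'(h)e_z,\qquad V=v^0+\PP(w^0\ab),\qquad D_t=\p_t+V\cdot\n .
\]
By Lemma~\ref{l:amb} and the identity in \eqref{key}, $V-v^0=O(1)$ and $\n V=O(1/m)$. So the flow $\Phi$ of $V$ satisfies $\n\Phi-\mathrm{Id}=O(1/m)$ and $\p_h\Phi=O(1)$. It follows that the classes $O(a)$ are the same in the Lagrangian coordinates of $V$, where $D_t$ becomes $\p_t$. The two versions of $\p_z$ differ by $O(1/m)\cdot\n$. The operator $D_t^{-1}$, taken with zero data at $t=0$ or at $t=T$, preserves the classes.

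For the rest of this section we use these Lagrangian coordinates. A \emph{cell} now means the product of a cell of the state with $I''$ and $[0,2T]$.

\subsection{Fingers}
On a cell choose a tame delay $\varsigma(y,h)\in[0,T]$ as follows. It equals $T$ near $|y-y_0|=m$ and near $\p I''$. For $h$ near $\overline{I'}$ it is independent of $h$, and it vanishes there when $|y-y_0|\le(1-\s)m$. Put $s=-\varsigma-\int_t^\infty\beta$ and
\[
b_0=B+A\,\mathsf b\big(A\varkappa s,\varkappa(z-z_0)\big),\qquad r_0=A\,\mathsf r\big(A\varkappa s,\varkappa(z-z_0)\big).
\]
These functions solve
\begin{equation}\label{toda2}
b_t=\beta rr_z,\qquad(\log r)_t=\beta b_z .
\end{equation}
By Lemma~\ref{l:toda}, $b_0$ and $\log r_0$ are tame. By \eqref{decay}, $r_0$ and $b_0-B-A\sin\varkappa(z-z_0)$ are negligible for $t\le1$ and near the lateral boundary of the cell. Also by \eqref{decay}, $r=r_0$ satisfies
\begin{equation}\label{integr}
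\int_0^{2T}\beta\sup_z\big(r+|r_z|+|r_{zz}|\big)\,dt\le\s^{-C}\qquad\text{for each }(y,h).
\end{equation}
Whenever $r$ or its derivatives appear as coefficients of a differential operator, we cut $r$ off near the lateral boundary. This changes the operator negligibly and removes the need for boundary conditions.

\begin{lemma}\label{l:energy}
On a cell, with an angle variable $\vt\in\T$, consider the system
\[
\p_tG+\beta\,\Pi\big(A_1\p_zG+A_2\p_\vt G+A_0G\big)+\beta A_3G=\Pi F,\qquad G|_{t=0}=0 .
\]
Here $\Pi$ is either the identity or the removal of the mean in $\vt$. Assume that:
\begin{itemize}
\item[-] the matrices $A_i$ and their first basic derivatives are $O(1)$;
\item[-] $A_1,A_2$ are symmetric and vanish near the lateral boundary;
\item[-] $A_3\ge-1/T$, and $A_3$ is independent of $\vt$;
\item[-] $\int\beta\sup_{z,\vt}(|A_0|+|\n_{z,\vt}A_1|+|\n_{z,\vt}A_2|)\,dt\le\s^{-C}$.
\end{itemize}
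If $F=O(a)$, then $G=O(\La^2a)$.
\end{lemma}

\begin{proof}
The operator $\Pi$ is an orthogonal projection that commutes with derivatives, and $G=\Pi G$. So existence and the $L^2_{z,\vt}$ estimate are those of a symmetric hyperbolic system. The growth factor is $\exp(\s^{-C})=\la^{o(1)}$.

Apply $i$ derivatives from $\{m\p_y,\p_h\}$ and $j$ derivatives from $\{\p_z,\p_\vt\}$. The commutator terms with the same $(i,j)$ have coefficients $\n_{z,\vt}A_{1,2}$, so they only change the growth factor to a power of itself. Every other term has smaller $i$, or the same $i$ and smaller $j$. By induction it is bounded in $L^2$ by $a\La^{i+j}\la^{o(1)}$. Sobolev embedding costs $\La^2$, and time derivatives are read off from the equation.
\end{proof}

We first absorb the error in (S3) into $b$ and $r$. This keeps that error from being passed to the next generation.

\begin{lemma}\label{l:fingers}
If $K$ is a large enough absolute constant, then on each cell \eqref{toda2} has a solution with $b|_{t=0}=w^0|_{t=0}$ and
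\[
b-b_0=O(\La^{-10}),\qquad\log(r/r_0)=O(\La^{-10}).
\]
\end{lemma}

\begin{proof}
Let $g_0=w^0|_{t=0}-B-A\sin\varkappa(z-z_0)$. Interpolation between (S1) and (S3) gives $g_0=O(\La^{-K/2})$. Put $b=b_0+g_0+r_0g$ and $r=r_0e^\ell$. Then \eqref{toda2} becomes
\[
\ell_t=\beta\,\p_z(g_0+r_0g),\qquad g_t=\beta\big(r_0e^{2\ell}\ell_z+(e^{2\ell}-1)\p_zr_0-g\,\p_zb_0\big).
\]
Since $\p_zb_0>0$, Lemma~\ref{l:energy} applies to the linearization at $\ell=g=0$. The iteration of Section~\ref{ss:orders} gives $\ell,g=O(\La^{C-K/2})$, with $C$ independent of $K$.
\end{proof}

This fixes $K$. The new $r$ also satisfies \eqref{integr}, and $b_z\ge-1/T$. Put
\[
w_\circ=b-r\cos\vt,\qquad\cL=\p_t+\beta\big(r\cos\vt\,\p_z-r_z\sin\vt\,\p_\vt\big).
\]
Equations \eqref{toda2} give $\cL w_\circ=0$. The operator $\cL$ preserves $dz\,d\vt$ and commutes with $\vt\mapsto-\vt$.

Next we widen the half period on which $w_\circ$ increases. Let $\chi$ solve $\cL\chi=0$ with the initial value $\chi_0(\vt)$ from \eqref{chi0}. Then $\chi$ is odd in $\vt$ and $|\chi|\le1-\s$. By \eqref{integr}, $\tan(\vt/2)$ changes along a trajectory by a factor of at most $\exp(\s^{-C})$. Since $d_1\exp(\s^{-C})\ll d'=(\log\la')^{-4}$,
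\begin{equation}\label{plateau}
\chi=1-\s\qquad\text{for }d'\le\vt\le\pi-d' .
\end{equation}
Define a new angle
\[
\theta=\vt+\int_0^\vt\chi\,d\vt+\theta_0(t,y,z,h).
\]
For a function of $\theta$ we write $\bar F$ for its mean and $F^*=F-\bar F$. We write $\p_\theta^{-1}$ for the primitive with zero mean, and $\{F,G\}=F_\theta G_z-F_zG_\theta$.

Since $\chi$ is odd, $\bar w_\circ=b$ and $w_\circ^*=-r\cos\vt$. The operator $\cL$ preserves $dz\,d\theta=(1+\chi)\,dz\,d\vt$, and its $z$-component is $-\beta w_\circ^*$. This determines its $\theta$-component up to a function independent of $\theta$. We choose $\p_t\theta_0$ so that the $\theta$-component has zero mean, with $\theta_0=0$ at $t=0$. In the variables $(z,\theta)$ we then have
\begin{equation}\label{Lform}
\cL=\p_t+\beta\{\psi,\cdot\},\qquad\psi=-\p_\theta^{-1}w_\circ^* .
\end{equation}
By Lemma~\ref{l:fingers}, the first eight basic derivatives of the coefficients of $\cL$ in the variables $(z,\vt)$ are $O(1)$. By \eqref{integr} and Gronwall's inequality the same is true of $\chi$. So the first basic derivatives of $\theta-\vt$ are $O(1)$. Also $\p_\vt\theta\ge\s$. Hence the change of angle preserves the classes $O(a)$.

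\begin{lemma}\label{l:lin}
Let $\iota\in\{0,1,-1\}$ and let $F=r\,O(a)$ on a cell. Then the solution of
\[
\cL Y+\iota\beta b_zY=F,\qquad Y|_{t=0}=0,
\]
is $r\,O(\La^Ca)$. Moreover, there is a function $\varpi=r\,O(\La^Ca)$, independent of the angle, such that the solution with right side $F+\varpi$ has $\bar Y=0$.
\end{lemma}

\begin{proof}
The function $G=Y/r$ solves
\[
\cL G+\beta r_z\cos\vt\,G+(1+\iota)\beta b_zG=F/r .
\]
Lemma~\ref{l:energy} with $\Pi=\mathrm{Id}$ gives the first claim.

Now apply Lemma~\ref{l:energy} with the other choice of $\Pi$ and with $(1+\chi)F$ in place of $F$. It gives $Y_1$ with zero mean in $\vt$, and $\varpi$ independent of $\vt$, such that
\[
(\cL+\iota\beta b_z)Y_1=(1+\chi)F+\varpi .
\]
Both are $r\,O(\La^Ca)$. Let $Y$ be the solution with right side $F+\varpi$. Then $(1+\chi)Y-Y_1$ solves the equation with right side $\chi\varpi$, which is odd in $\vt$. So $(1+\chi)Y-Y_1$ is odd. Hence $(1+\chi)Y$ has zero mean in $\vt$, that is, $\bar Y=0$.
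\end{proof}

\section{Darcy flow}\label{s:darcy}

\subsection{Profiles}
We return to Eulerian coordinates and use a two-scale calculus with an unknown phase, in the spirit of \cite{cheverry}. A \emph{profile of size $a$} is a function $F(t,x,h,\theta)$ such that $\bar F=O(a)$, while $F^*=r\,O(a)$ on the cells and $F^*=0$ elsewhere. No matching condition arises, because $r$ is negligible near the lateral boundaries. Sizes multiply under products.

An operator on profiles is \emph{bounded} if it multiplies sizes by at most $\La^C$. It is \emph{small} if it multiplies them by at most $\La^C/m$. We write $\simeq$ for equality up to small operators. For example, the operator $\p_y$ at fixed $\theta$ is small, and so is $[D_t,\PP]$ acting on means.

Extend $\cL$ as $D_t$ outside the cells. It has a bounded right inverse: to solve $\cL g=F$, subtract $D_t^{-1}\bar F$ from $g$ and use Lemma~\ref{l:lin} for the rest.

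Let $\f_0$ solve $D_t\f_0=0$ with $\f_0=y$ at $t=T$. We use phases
\[
\f=\f_0+\tilde\f,\qquad\tilde\f=O(\La^C/m),\qquad\tilde\f|_{t=T}=0 .
\]
Then $\n\f=e_y+O(\La^C/m)$ and $\p_h\f=O(1)$. The condition at $t=T$ makes the new layers exactly parallel at the end of the step.

A profile $F$ represents the function $F(t,x,h,M\f)$. Thus $\n$ acts on profiles as $\n_x+M\n\f\,\p_\theta$, where $\n_x$ is taken at fixed $\theta$. On oscillating parts, $\Delta$ is inverted by a finite Neumann series with leading term $(M|\n\f|\p_\theta)^{-2}$, each further term gaining $\La^C/M$. So $\n^2\Delta^{-1}$, $\PP$ and $\QQ$ are bounded on profiles, and so are their derivatives with respect to $\tilde\f$. Low frequency projections annihilate oscillating parts. The leading term of the series gives
\begin{equation}\label{Posc}
\PP F^*\simeq F^*_z\,e_z .
\end{equation}
It also shows that, for a scalar $F$ of size $1$,
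\begin{equation}\label{Qosc}
\text{the $y$- and $z$-components of $\QQ(F^*e_z)$ have sizes $\La^C/m$ and $\La^C/m^2$.}
\end{equation}
If $\diver v=0$, then $M\n\f\cdot v^*=-\p_\theta^{-1}\diver_xv^*$. If also $\f$ is transported by $\bar v$, then $\p_t+v\cdot\n$ acts on profiles as
\begin{equation}\label{Dprof}
\cD=D_t+(v-V)\cdot\n_x-\big(\p_\theta^{-1}\diver_xv^*\big)\p_\theta .
\end{equation}
The large factor $M$ does not appear in this formula.

\subsection{Solution of the Darcy system}
Extend $w_\circ$ outside the cells as the solution of $D_tw_\circ=0$ with initial value $w^0|_{t=0}$.

\begin{lemma}\label{l:darcy}
The system
\begin{equation}\label{darcy}
\cD w=0,\qquad(\p_t+\bar v\cdot\n)\f=0,\qquad v=v^0+\PP(w\ab)
\end{equation}
has a solution with $w=w^0$ at $t=0$, such that $w-w_\circ$ and $\tilde\f$ have size $\La^C/m$. At this solution $\cD\simeq\cL$, and both $\cD$ and the linearization of \eqref{darcy} have bounded right inverses.
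\end{lemma}

\begin{proof}
Take first $(w,\f)=(w_\circ,\f_0)$. We have
\[
D_t(\bar w_\circ-w^0)\simeq\p_z(\beta r^2/2)-\diver\big(w^0(V-v^0)\big).
\]
Apply $\PP(e_z\,\cdot)$, commute it with $D_t$, and use \eqref{key}. This shows that $\bar v-V=\PP((\bar w_\circ-w^0)\ab)$ has size $\La^C/m$. By \eqref{Posc}, $v^*\simeq\beta\psi_\theta e_z$. So \eqref{Lform} and \eqref{Dprof} give $\cD\simeq\cL$, and the residual of \eqref{darcy} has size $\La^C/m$.

Up to small operators, the linearized system for a variation $(w',\f')$ is
\begin{equation}\label{lind}
\cL w'+\beta\{\psi',w_\circ\}+V'_z\,\p_zw_\circ=F,\qquad D_t\f'+V'\cdot\n\f_0=F_\f,
\end{equation}
where $\psi'=-\p_\theta^{-1}w'^*$ and $V'=\PP(\bar w'\ab)$. To see that $\f'$ drops out of the first equation, note that the leading term of $v^*$ is
\[
-\beta w^*\big(e_z-\p_z\f\,\n\f/|\n\f|^2\big).
\]
The variation of its $z$-component contains the small factor $\p_z\f$. Its $y$-component enters \eqref{Dprof} only together with $\p_y$. The second equation in \eqref{lind} is solved by integration from $t=T$, so it remains to solve the first.

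\emph{Without the term containing $V'$.} To solve $\cL w'+\beta\{\psi',w_\circ\}=F_1$, put
\[
w'=g-\{\Xi,w_\circ\},\qquad\cL g=F_1 .
\]
By the Jacobi identity, $\cL\{\Xi,w_\circ\}=\{\cL\Xi,w_\circ\}$. So it suffices to have $\cL\Xi=\beta\psi'$. Differentiate this in $\theta$ and put $Y=\Xi_\theta$. We obtain
\[
\cL Y+\beta\{\Xi,w_\circ^*\}=\beta\big(\{\Xi,w_\circ\}-g\big)^* .
\]
Both sides have zero mean. The brackets with $w^*_\circ$ cancel in the oscillating parts, and what remains is
\[
(\cL Y)^*-\beta b_zY=-\beta g^*,\qquad\bar Y=0 .
\]
Lemma~\ref{l:lin} solves this equation. We then set $\Xi^*=\p_\theta^{-1}Y$ and $D_t\bar\Xi=-\beta\overline{\{\psi,\Xi^*\}}$. The map $F_1\mapsto w'$ is bounded.

\emph{With the term containing $V'$.} Put $V''=-\beta\eta'D_t^{-1}\PP(\bar Fe_z)$, and use the previous step with $F_1=F-V''_z\p_zw_\circ$. The mean of a bracket is a $z$-derivative, and $\p_zV''\simeq0$ by \eqref{key}. So $D_t\bar w'-\bar F$ is a $z$-derivative up to small terms. By \eqref{key} again, $D_t\PP(\bar w'e_z)\simeq\PP(\bar Fe_z)$. Thus $V'\simeq V''$, and \eqref{lind} holds up to a small error.

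The iteration of Section~\ref{ss:orders} now applies with $L=\La^C$ and $a=\La^C/m$. Neumann series give the right inverses.
\end{proof}

\subsection{Two more linear problems}
In this subsection $v$, $w$ and $\cD$ are those of Lemma~\ref{l:darcy}. The equations
\begin{equation}\label{lie}
\cD E-E\cdot\n v=F,\qquad\cD\zeta+(\n v)^T\zeta=F
\end{equation}
can be solved in profiles, with zero initial data, at the loss of a factor $m^C$. Here $((\n v)^T\zeta)_i=\p_iv\cdot\zeta$. Indeed, add a profile to $\Phi^{-1}$ to obtain a map $Z$ with $\cD Z=0$ and $Z|_{t=0}=x$. Then $\n Z$ has size $m^C$ and determinant $1$. The substitutions $E=(\n Z)^{-1}G$ and $\zeta=(\n Z)^TG$ reduce \eqref{lie} to the inversion of $\cD$.

The deviation from Darcy's law will be governed by the operator
\[
\cM\zeta=\cD\zeta+(\n v)^T\QQ\zeta+(\n\PP\zeta)^T\QQ(w\ab).
\]

\begin{lemma}\label{l:M}
For $F$ of size $a$, the equation $\cM\zeta=F$ has a solution of size $m^Ca$ that vanishes at $t=0$. Its part $\PP\zeta$ has size $\La^Ca$. If $F_z^*$ has size $a/m$, then $(\PP\zeta)^*$ has size $\La^Ca/m$.
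\end{lemma}

\begin{proof}
Suppose first that $\diver\zeta=0$. Then $\zeta^*\simeq Ye_z$ with $Y=\zeta_z^*$, and $\p_z\bar\zeta_z\simeq0$. Moreover
\[
\PP\cM\zeta=\PP\big[\cD\zeta-\zeta\cdot\n\QQ(w\ab)\big].
\]
By \eqref{key}, $\zeta\cdot\n\QQ(\bar w\ab)\simeq-\beta\eta'\zeta_z\,\p_z\bar w\,e_z$. By \eqref{Qosc},
\[
\zeta\cdot\n\QQ(w^*\ab)\simeq M(\n\f\cdot\bar\zeta)\,\p_\theta\QQ(w^*\ab).
\]
Since $M\le\La^Cm$, the right side is bounded, has zero mean, and has a small $z$-component. So its projection is small by \eqref{Posc}.

Apart from $D_t\bar\zeta$, the mean terms have the form $e_z\p_z(\cdots)$ up to small errors. Using \eqref{key} and \eqref{Posc}, we get
\[
\overline{\PP\cM\zeta}\simeq D_t\bar\zeta,\qquad(\PP\cM\zeta)^*\simeq\big((\cL Y)^*+\beta b_zY\big)e_z .
\]
So an approximate solution of $\PP\cM\zeta=\PP F$ is $\PP(D_t^{-1}\PP\bar F+Ye_z)$, where $Y$ is given by Lemma~\ref{l:lin} with $\iota=1$, right side $F^*_z$ and $\bar Y=0$. A Neumann series corrects it by terms of size $\La^Ca/m$. This gives a divergence-free solution $\zeta_1$ with the bounds claimed for $\PP\zeta$.

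The remainder $F-\cM\zeta_1$ is a gradient. Let $\zeta_2$ solve the second equation in \eqref{lie} with this right side. Since $\n\cD g=\cD\n g+(\n v)^T\n g$, the field $\zeta_2$ is a gradient. Hence $\cM\zeta_2=F-\cM\zeta_1$, and we take $\zeta=\zeta_1+\zeta_2$.
\end{proof}

\section{Vibration and the Euler equations}\label{s:euler}

\subsection{Equations in the moving frame}
Put
\[
\mathbf n=(\sqrt2\cos\Omega t,\,-1),\qquad\alpha=\beta\eta'\,\mathbf n,\qquad X=-\frac{\beta\eta\,\mathbf n}{2\la\tau}.
\]
We let $(t,x,h)$ label the physical point $(x/\la+X,\,h)$ at physical time $\tau t$. The time average of $\alpha$ over the vibration is $\ab$. The key fact is that the traceless matrix
\begin{equation}\label{Gamma}
\Gamma=\alpha\otimes\alpha-\tfrac12|\alpha|^2\mathrm{Id}
=(\beta\eta')^2\begin{pmatrix}\frac12\cos2\Omega t&-\sqrt2\cos\Omega t\\-\sqrt2\cos\Omega t&-\frac12\cos2\Omega t\end{pmatrix}
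\end{equation}
has zero average.

To handle the dependence on $h$, we describe the flow as streaming with speed $w$ along nearly axial lines, which are themselves carried by a field $\mathbf v=(v,v_3)$. This is the representation of Frieman and Rotenberg \cite{fr}. With a second field $\mathbf E=(E,E_3)$, put
\[
\cD=\p_t+v\cdot\n+\la^{-1}v_3\p_h,\qquad\cE=\p_h+E\cdot\n+\la^{-1}E_3\p_h .
\]
We require
\begin{equation}\label{kin}
\cD w=0,\qquad\cD\mathbf E=\cE\mathbf v,\qquad\diver v+\la^{-1}\p_hv_3=0,
\end{equation}
with $w=w^0$ and $\mathbf E=0$ at $t=0$. The second equation says that $[\cD,\cE]=0$. So $\cE w$ and the divergence of $\cE$ are transported by $\cD$, and they stay zero.

Our fluid is the one whose material derivative is $\cD+\tau w\cE$. It is incompressible, and its physical axial velocity is
\[
W=w+\la^{-1}wE_3+(\la\tau)^{-1}v_3 .
\]
Along its trajectories $dh/dt=\tau W$, and the second derivative of $(x,\la h)$ is
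\[
(J,J_3)=\cD\mathbf v+2\tau w\,\cE\mathbf v+\tau^2w^2\cE\mathbf E .
\]
We take the physical transversal force to be $\tau^{-2}\p_t^2X$. Differentiating $x+\la X$ twice along trajectories, we find that \eqref{ee} is equivalent to
\begin{gather}
H+\n p=0,\qquad H:=J-W\p_t\alpha-\frac\tau2W^2\p_h\alpha-\frac{J_3\,\alpha}{2\la\tau},\label{mom1}\\
J_3+\la^{-1}\p_hp+\frac{\alpha\cdot\n p}{2\la\tau}=\la\tau^2f_3 .\label{mom2}
\end{gather}
We define $p$ by $\n p=-\QQ H$. Then \eqref{mom1} says that $H$ is a gradient.

Let $\Sl$ be a smooth projection onto physical transversal frequencies below $1/\tau$, and let $\langle\cdot\rangle_x$ be the mean in $x$. We choose the axial force
\begin{equation}\label{f3}
\la\tau^2f_3=\la^{-1}\Sl\,\p_hp+\langle J_3\rangle_x ,
\end{equation}
and we require $\langle v_3\rangle_x=0$. The mean of \eqref{mom2} then holds automatically.

To satisfy the last equation in \eqref{kin}, we write
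\begin{equation}\label{vdef}
v=v^0+w\alpha+\zeta-\n\phi,\qquad\Delta\phi=\diver(w\alpha+\zeta)+\la^{-1}\p_hv_3 .
\end{equation}
The unknown is the profile $U=(w,\tilde\f,\zeta,v_3,\mathbf E)$, with $\tilde\f$ independent of $\theta$. The phase is transported by the mean velocity:
\begin{equation}\label{phase}
(\p_t+\bar v\cdot\n+\la^{-1}\bar v_3\p_h)\f=0 .
\end{equation}

Call a term \emph{minor} if it and its first two derivatives with respect to $(U,D_tU)$ have size at most $m^C\tau^{1/2}$ whenever $U$ and $D_tU$ are bounded by a fixed power of $m$. The term $\n(p-p^0)$ has size $m^C\Omega$. The multiplier $(1-\Sl)\la^{-1}\n\Delta^{-1}$ gains a factor $\tau$, and $\p_hp^0=0$. So \eqref{mom2} and \eqref{f3} reduce to
\begin{equation}\label{v3eq}
\cD v_3-\langle\cD v_3\rangle_x=-\frac{\alpha\cdot\n p^0}{2\la\tau}+\text{minor terms}.
\end{equation}
The first term on the right is a given source of size $\kappa$.

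Next, $H=\cD v-w\p_t\alpha$ up to minor terms. We insert \eqref{vdef} and use
\begin{gather*}
\cD v^0=-\n p^0+(v-v^0)\cdot\n v^0,\\
\cD\n\phi=\n\cD\phi-(\n v)^T\n\phi-\la^{-1}\p_h\phi\,\n v_3 .
\end{gather*}
The large term $w\p_t\alpha$ cancels. The only term quadratic in $\alpha$ is the following part of $(\n v)^T\n\phi$:
\[
\mathcal B:=\big(\n\PP(w\alpha)\big)^T\QQ(w\alpha)=\big(\alpha\cdot\QQ(w\alpha)\big)\n w-\tfrac12\n|\QQ(w\alpha)|^2 .
\]
Here $\alpha\cdot\QQ(w\alpha)=\frac12|\alpha|^2(w-\langle w\rangle_x)+\Gamma:\n^2\Delta^{-1}w$. So $\mathcal B$ equals $(\Gamma:\n^2\Delta^{-1}w)\n w$ up to a gradient. Therefore $H$ is a gradient if
\begin{multline}\label{zeq}
\cD\zeta+\big[(\n v)^T\n\phi-\mathcal B\big]+\big(\Gamma:\n^2\Delta^{-1}w\big)\n w\\
+\la^{-1}\p_h\phi\,\n v_3+(v-v^0)\cdot\n v^0=\text{minor terms}.
\end{multline}
The right side is explicitly $\cD v-w\,\cD\alpha-H$.

\subsection{Averaging}
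Consider the first two equations in \eqref{kin} together with \eqref{phase}, \eqref{v3eq} and \eqref{zeq}. The square bracket in \eqref{zeq} is affine in $\alpha$. So by \eqref{Gamma} the system has the form
\[
D_tU=\cF_0(U)+\sum_{j=1,2}\cos(j\Omega t)\,\cF_j(U)+\text{the source in \eqref{v3eq}}+\text{minor terms}.
\]
The operator $\cF_0$ is obtained by replacing $\alpha$ by $\ab$ and $\Gamma$ by $0$. The operators $\cF_j$ lose at most a factor $m^C$ and contain no fast time dependence. By Lemma~\ref{l:amb}, $D_t[\cF_j(U)]$ is controlled by $(U,D_tU)$ with the same loss.

Substitute
\[
U=\hat U+\sum_{j=1,2}\frac{\sin j\Omega t}{j\Omega}\,\cF_j(\hat U).
\]
This removes the oscillating terms. The terms it creates are minor, since $1/\Omega=\tau^{1/2}$. Note that $U=\hat U$ for $t\le1$ and for $t\ge T-1$.

We solve the resulting system by the iteration of Section~\ref{ss:orders}, measuring unknowns together with their $D_t$-derivatives. The starting point is $\zeta=0$, $v_3=E_3=0$, with $(w,\f)$ from Lemma~\ref{l:darcy} and with $E$ solving the first equation in \eqref{lie} for $F=\p_hv$. Its residual has size $m^C\kappa$. In \eqref{zeq} the residual is
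\begin{equation}\label{src}
F=(\n v^0)^T\QQ(w\ab)+\PP(w\ab)\cdot\n v^0
\end{equation}
plus minor terms.

Up to errors of relative size $m^C\kappa$, the linearization at the starting point is triangular, in the order
\[
v_3,\qquad\zeta,\qquad(w,\tilde\f),\qquad E_3,\qquad E .
\]
Indeed, when $\zeta=v_3=0$, the averaged equation \eqref{zeq} depends on $(w,\f)$ only through \eqref{src}, and $\mathbf E$ enters the other equations only through minor terms. The diagonal blocks are, in the same order, $\cD$, $\cM$, the linearization of \eqref{darcy}, $\cD$, and the first operator in \eqref{lie}. All of them were inverted in Section~\ref{s:darcy} with loss at most $m^C$. The $D_t$-derivatives of their solutions are read off from the equations. The inverse of $\cD$ preserves zero mean in $x$, because the Darcy velocity is divergence-free.

So the iteration applies with $L=m^C$ and $a=m^C\kappa$. It gives a solution that differs from the starting point by $m^C\kappa$, and from the first iterate by $m^C\kappa^2$.

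Every operation used is local in $h$. Every integration starts from zero data at $t=0$, except that of the phase, which affects only oscillating parts. Therefore:
\begin{itemize}
\item[-] for $t\le1$, and for $h\notin\supp\eta$, the solution is $u^0$;
\item[-] for $h$ near $\overline{I'}$, the profile $U$ and the phase are independent of $h$, and $\mathbf E=0$.
\end{itemize}
In the second region we need a sharper bound on $\zeta$. By \eqref{Posc} and \eqref{Qosc}, the oscillating $z$-component of \eqref{src} is $-\beta w^*\p_zv^0_z$ up to terms of size $\La^C\kappa/m$. By Lemma~\ref{l:amb}, this term also has size $\La^C\kappa/m$. This is the purpose of the last condition in (S2). Since $\p_h=0$ in this region, $v_3$ does not enter the averaged equation \eqref{zeq}. So Lemma~\ref{l:M}, applied to the first iterate, shows that for $h$ near $\overline{I'}$
\begin{equation}\label{sharp}
\PP\zeta\ \text{ has size }\La^C\kappa,\qquad(\PP\zeta)^*\ \text{ has size }\La^C\kappa/m .
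\end{equation}

\subsection{Proof of Proposition \ref{p:step}}\label{ss:end}

\emph{The new state.} Take $t=T$ and $h\in I'$. There $\alpha=0$, $X=0$, $\f=y$ and $v=v^0+\PP\zeta$. Each $z$-derivative of $(v,W)$ costs $\La$, and each $y$-derivative costs $M\La$. By \eqref{primed}, truncation to the physical frequencies
\[
|\xi_y|\le\la'\La',\qquad|\xi_z|\le\la\La'\le\la'/m'
\]
changes $(v,W)$ negligibly. Let $u^1$ be the unforced columnar solution that takes the truncated value at $t=T$. It satisfies (S1) with $y$ and $z$ exchanged.

By Lemma~\ref{l:amb} and \eqref{sharp},
\[
|\n v|\le\La^C\kappa,\qquad|\p_zv_z|\le\La^C\kappa/m .
\]
For the second bound we used $\p_z\overline{\PP\zeta}_z=-\p_y\overline{\PP\zeta}_y$ and $\p_z\f=0$. By \eqref{primed}, $\kappa'/\tau'\ge\La^{1/(3\gamma)}\kappa/\tau$ and $m'\le\La^2m$. So the two gradient bounds in (S2) hold if $\gamma_0$ is small. The function $w$ is transported, and the supremum of the physical velocity changes by at most $\kappa^{1/2}\le\s-\s'$. This gives the first bound in (S2).

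For (S3), consider the part of an old cell on which $\varsigma=0$ and Lemma~\ref{l:toda}(iv) applies. It is a rectangle that fills a fraction $1-C\s$ of the cell, and $r\ge(1-2\s)A$ on it at $t=T$. The map $\Phi$ preserves area and is bi-Lipschitz with constant $2$. So all but a fraction $\s$ of the image of this rectangle can be tiled by coordinate squares of side $2m'/M$.

On each square, freeze the slow variable $x$ in $w_\circ$ at the centre. By Lemma~\ref{l:darcy}, the result differs from $W$ by at most
\[
\La^2m'/M+\La^C/m\le(\La')^{-K}.
\]
By \eqref{plateau}, on the part $d'\le\vt\le\pi-d'$ of each period the frozen profile equals
\[
b+r\sin\frac{My-\theta_1}{2-\s}
\]
for some constant $\theta_1$. The corresponding strips of the square are cells for $(\la',\gamma')$, with $\varkappa=1/(2-\s)$. They fill a fraction $1-C\s$ of the square. This proves the bounds on $\mu'$ and $\mathfrak a'$.

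\emph{Gluing.} For $t\ge T-1$ and $h$ near $\overline{I'}$, our field is columnar, and both $X$ and the force \eqref{f3} vanish up to negligible terms. So it solves the unforced equations up to negligible terms. As in Lemma~\ref{l:amb}, the planar part of $u^1$ has gradient at most $\La^C\kappa\ll1/T$ on $[T-1,2T]$, and all derivatives of $u^1$ are polynomially bounded. The $L^2$ stability estimates for the planar Euler equations and for the transport equation show that our field differs negligibly from $u^1$ there. The pressures then differ negligibly as well.

With cutoffs in $(t,h)$ we now make the velocity and pressure exactly equal to $(u^0,p^0)$ and $(u^1,p^1)$ in the regions required by (a) and (b). The three-dimensional divergence $\mathfrak d$ of the result is negligible, and it vanishes in those regions. In particular $\langle u_3\rangle_x-\langle u^0_3\rangle_x$ is negligible. By adding a negligible constant to $u^1_3$ beforehand, we may assume that this difference also vanishes in those regions. In physical variables, subtract the field
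\[
\big(\n\Delta^{-1}(\mathfrak d-\langle\mathfrak d\rangle_x),\ \langle u_3\rangle_x-\langle u^0_3\rangle_x\big).
\]
The result $u$ is exactly divergence-free, and $|u|\le3$. Define $f$ by \eqref{ee}. Then (a) and (b) hold.

\emph{The force.} Up to negligible terms, $f$ consists of $\tau^{-2}\p_t^2X$ and of \eqref{f3}. The first part has physical $C^j$ norm at most $\la^{-1}\tau^{-2j-5}$.

The second part is $(\la\tau^2)^{-1}\Sl F$, where $F=O(m^C\Omega)$ is independent of $\theta$. A physical transversal derivative of $\Sl F$ costs $1/\tau$, and an axial one costs $\La$. For time derivatives we use repeatedly the identity
\[
\p_t\Sl F=\Sl D^0_tF-\Sl\diver(v^0F).
\]
Here $v^0=O(\la\tau)$, and the operator $\Sl\diver$ has norm at most $C/(\la\tau)$. So a physical time derivative costs at most $\Omega\La/\tau\ll\tau^{-2}$. The shift by $X$ does not affect these bounds. Hence, with $N$ large,
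\[
\|f\|_{C^j}\le C\la^{-1}\tau^{-2j-5}\le\la^{-1/2}\qquad\text{for }j\le1/(10\gamma).
\]
This proves (c), and with it Proposition~\ref{p:step} and Theorem~\ref{t:main}. \qed

\section{Energy flux and intermittency}

\subsection{Application to the scaling laws}
Let $u_{<q}$ be the Littlewood--Paley projection of $u$ onto frequencies below $2^q$. The energy flux towards small scales is
\[
\Pi_q=-\int_{\T^3}(u\otimes u):\n_{x,h}\,u_{<q}.
\]

\begin{corollary}\label{c:int}
The solution constructed for Theorem~\ref{t:main} has the following properties.
\begin{itemize}
\item[(i)] It extends backward in time to a smooth solution that starts from rest, still with $\|f\|_{C^k}<\delta$.
\item[(ii)] $\lim_{q\to\infty}\int_0^{T_*}\Pi_q\,dt$ exists and is at least $\frac12-\delta$.
\item[(iii)] $u\notin L^2(0,T_*;H^s)$ for any $s>0$. In particular $\varepsilon=\infty$, and the dimension \eqref{dim} is $D=3$.
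\end{itemize}
\end{corollary}

\begin{proof}
(i) Near $t=0$ the flow is a steady shear and $f=0$. Precede it by $c(t)u(0)$, where $c$ increases slowly from $0$ to $1$. The force is $c'(t)u(0)$.

(ii) Test \eqref{ee} against $u_{<q}$, integrate over $[0,T_*]$, and let $q\to\infty$. Comparing with the energy equality on $[0,T_*)$, we find that the limit equals
\[
\tfrac12\Big(\lim_{t\uparrow T_*}\|u(t)\|_2^2-\|u(T_*)\|_2^2\Big).
\]

(iii) We may assume $s<1$. By (S3) and the fractional Poincar\'e inequality on squares of side comparable to $1/\la_n$, the $n$-th state has $\|w\|_{H^s}\gtrsim\la_n^s$. For $t_n\le t\le t_n+\tau_n/2$ and $h\in I_n$, this function is transported by a flow that is bi-Lipschitz with constant $2$. So the same bound holds on that time interval, and
\[
\int_0^{T_*}\|u\|_{H^s}^2\,dt\gtrsim\la_n^{2s-\gamma_n}\to\infty .
\]
If $\varepsilon$ were finite, $u$ would belong to $L^2H^s$ for $s<1/3$. Since $u$ is bounded, $\langle|u_q|^3\rangle\le C\langle|u_q|^2\rangle$, and so $\langle|u_q|^2\rangle\le CV_q$. If $D<3$, the right side would decay exponentially in $q$, and again $u$ would belong to some $L^2H^s$.
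\end{proof}

Thus smoothness up to the blow-up time does not imply the hypothesis $\varepsilon<\infty$ of \cite{cs}, even for bounded solutions with a smooth force. Without that hypothesis, the value $D=3$ does not imply Kolmogorov's spectrum.

\subsection{Remarks: future research}\label{s:future}
Three questions remain open here.

The first is whether the force can be removed. Our force is small and smooth, but it steers every step, so it cannot simply be absorbed into the initial data.

The second is whether a smooth solution can lose energy while $\varepsilon<\infty$. Our cascade spends the time $\la^{-o(1)}$ at frequency $\la$, which is much longer than Kolmogorov's $\la^{-2/3}$.

The third concerns the Navier--Stokes equations with the same data and force. By weak-strong stability their solutions converge to $u$ before $T_*$ as the viscosity vanishes, so their energy reaches arbitrarily small scales. We have not proved that viscosity then dissipates it.

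\begin{thebibliography}{99}
\bibitem{ab} L. Alp\"oge and T. Buckmaster, manuscripts on blow-up for the Boussinesq and Euler equations with smooth forcing, 2026; described in \cite[Section 1]{abc}.
\bibitem{abc} L. Alp\"oge, T. Buckmaster and M. P. Coiculescu, \emph{Finite-time singularity formation for the three-dimensional Euler equations}, arXiv:2611.26772.
\bibitem{bd} E. Bru\`e and C. De Lellis, \emph{Anomalous dissipation for the forced 3D Navier--Stokes equations}, Comm. Math. Phys. 400 (2023).
\bibitem{bdsv} T. Buckmaster, C. De Lellis, L. Sz\'ekelyhidi Jr. and V. Vicol, \emph{Onsager's conjecture for admissible weak solutions}, Comm. Pure Appl. Math. 72 (2019).
\bibitem{cw} D. Chae and J. Wolf, \emph{Energy concentrations and Type I blow-up for the 3D Euler equations}, arXiv:1706.02020.
\bibitem{ccfs} A. Cheskidov, P. Constantin, S. Friedlander and R. Shvydkoy, \emph{Energy conservation and Onsager's conjecture for the Euler equations}, Nonlinearity 21 (2008).
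\bibitem{cp} A. Cheskidov and Q. Peng, \emph{Anomalous dissipation at Onsager-critical regularity}, arXiv:2512.24568.
\bibitem{cs} A. Cheskidov and R. Shvydkoy, \emph{Euler equations and turbulence: analytical approach to intermittency}, arXiv:1202.1460.
\bibitem{cheverry} C. Cheverry, \emph{Cascade of phases in turbulent flows}, Bull. Soc. Math. France 134 (2006).
\bibitem{cet} P. Constantin, W. E and E. S. Titi, \emph{Onsager's conjecture on the energy conservation for solutions of Euler's equation}, Comm. Math. Phys. 165 (1994).
\bibitem{cm1} D. C\'ordoba and L. Mart\'inez-Zoroa, \emph{Blow-up for the incompressible 3D-Euler equations with uniform $C^{1,\frac12-\epsilon}\cap L^2$ force}, preprint, 2023.
\bibitem{cm2} D. C\'ordoba and L. Mart\'inez-Zoroa, \emph{Finite time singularities of smooth solutions for the 2D incompressible porous media (IPM) equation with a smooth source}, arXiv:2410.22920.
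\bibitem{dm} P. Deift and K. T-R McLaughlin, \emph{A continuum limit of the Toda lattice}, Mem. Amer. Math. Soc. 131 (1998).
\bibitem{fr} E. Frieman and M. Rotenberg, \emph{On hydromagnetic stability of stationary equilibria}, Rev. Mod. Phys. 32 (1960).
\bibitem{gl} G. Z. Gershuni and D. V. Lyubimov, \emph{Thermal Vibrational Convection}, Wiley, 1998.
\bibitem{isett} P. Isett, \emph{A proof of Onsager's conjecture}, Ann. of Math. 188 (2018).
\bibitem{ls} T. M. Leslie and R. Shvydkoy, \emph{The energy measure for the Euler and Navier--Stokes equations}, arXiv:1705.04420.
\bibitem{nv} M. Novack and V. Vicol, \emph{An intermittent Onsager theorem}, Invent. Math. 233 (2023).
\bibitem{onsager} L. Onsager, \emph{Statistical hydrodynamics}, Nuovo Cimento Suppl. 6 (1949).
\bibitem{openai} OpenAI, \emph{Finite time blowup for the Euler equation}, preprint, 2026; exposition by F. Zheng, arXiv:2610.02509.
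\bibitem{shv} R. Shvydkoy, \emph{A study of energy concentration and drain in incompressible fluids}, Nonlinearity 26 (2013).
\bibitem{yortsos} Y. C. Yortsos, \emph{A theoretical analysis of vertical flow equilibrium}, Transp. Porous Media 18 (1995).
\end{thebibliography}

\end{document}
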